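\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\owe}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\step}[1]{\medskip\noindent\textsc{#1:}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nef}{Nef}
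\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\length}{length}

\title{Crepant partial resolutions of $\C^3/G$ and the stability parameters that define them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite subgroup $G\subset\SL(3,\C)$, every projective crepant resolution of $\C^3/G$ is a moduli space of $\theta$-stable $G$-constellations, by Craw--Ishii in the Abelian case and Yamagishi in general. We prove that for every $\theta$, generic or not, the coherent component of the moduli space of $\theta$-semistable $G$-constellations is normal and crepant over $\C^3/G$, and that every polarised projective crepant partial resolution arises in this way. We also find all the parameters that give a prescribed one. For a polarised resolution they form a disjoint union of real tori indexed by a Weyl group; in general the tori are divided by a finite reflection group. The main tool is a description of the tautological bundles as solutions of a maximisation problem.
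\end{abstract}

\section{Introduction}

Let $G\subset\SL(3,\C)$ be a finite subgroup with regular representation $R$ and representation ring $R(G)$, and put $X=\C^3/G$. A \emph{$G$-constellation} is an equivariant coherent sheaf on $\C^3$ whose space of sections is a copy of $R$. Given a parameter in
\[
\Theta:=\{\theta\in\Hom_\Z(R(G),\R)\mid\theta(R)=0\},
\]
one calls it \emph{$\theta$-stable} (or \emph{$\theta$-semistable}) when $\theta$ is positive (or nonnegative) on its nonzero proper equivariant subsheaves. For rational $\theta$, geometric invariant theory provides a moduli space $\Mbar_\theta$ of semistable $G$-constellations with an ample fractional line bundle $\owe(1)$. The \emph{coherent component} $Y_\theta\subset\Mbar_\theta$ is the reduced closure of the locus of free orbits.

For generic $\theta$ the method of Bridgeland, King and Reid~\cite{BKR} shows that $\Mbar_\theta=Y_\theta$ is a crepant resolution of $X$. Craw and Ishii~\cite{CI} proved that every projective crepant resolution occurs in this way when $G$ is Abelian, and Yamagishi~\cite{Ya} proved the same for all $G$. These theorems leave two questions: which varieties occur when $\theta$ is not generic, and which parameters give a prescribed variety? We answer both. By a \emph{crepant partial resolution} we mean a normal variety $Z$ with a crepant projective birational morphism to $X$.

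\begin{theorem}\label{thm:main}
Let $G\subset\SL(3,\C)$ be any finite subgroup.
\begin{enumerate}
\item[(i)] For every rational $\theta\in\Theta$, the coherent component $Y_\theta$ is a crepant partial resolution of $X$. In particular, it is normal.
\item[(ii)] For every crepant partial resolution $Z$ and every ample $\lambda\in\Pic(Z)_\Q$, there is a rational $\theta$ with $(Y_\theta,\owe(1))\cong(Z,\lambda)$. If $Z$ is smooth, then $\theta$ may be chosen generic.
\end{enumerate}
\end{theorem}

One cannot replace $Y_\theta$ by $\Mbar_\theta$. Indeed, Theorem~\ref{thm:fibres} below shows that $Z=X$ arises only from $\theta=0$, and $\Mbar_0$ is reducible when the singularity is not isolated~\cite[Remark~2.3]{CI}.

The pairs $(Z,\lambda)$ correspond to the rational points $\lambda$ of the movable cone $\Mov$ of a crepant resolution, and we write $Z=Z_\lambda$. The assignment $\theta\mapsto(Y_\theta,\owe(1))$ extends to a piecewise linear map $L\colon\Theta\to\Mov$, and the second question asks for its fibres. Let $E_1,\dots,E_g$ be the compact exceptional divisors of a crepant resolution, so $g$ is the number of conjugacy classes of age two~\cite{IR}. Set
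\[
\Lambda=\bigoplus_{i=1}^g\Z E_i,\qquad B=\Lambda\otimes\R,\qquad q_\lambda(\beta,\beta')=-\lambda\cdot\beta\cdot\beta',
\]
where the product is computed on a resolution on which $\lambda$ is nef. The radical $B_\lambda\subseteq B$ of $q_\lambda$ is spanned by the $E_i$ that are contracted to points of $Z_\lambda$. The $q_\lambda$-orthogonal reflections in the $E_i$ that are contracted to curves generate a finite group $W_\lambda$ acting on the torus $\TT_\lambda=B/(\Lambda+B_\lambda)$. Finally, the lines of Du Val singularities of $X$ define a Weyl group $W$. It acts on a vector space containing the restriction $\bar\lambda$ of $\lambda$ to the transversal slices (see \S\ref{sec:weyl}).

\begin{theorem}\label{thm:fibres}
For every $\lambda\in\Mov$, the map $\Pi$ constructed in \S\ref{sec:Pi} induces a homeomorphism
\[
W\bar\lambda\times(\TT_\lambda/W_\lambda)\overset{\sim}{\longrightarrow}L^{-1}(\lambda).
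\]
In particular, if $\lambda$ is ample on a crepant resolution, then $L^{-1}(\lambda)$ is a disjoint union of exactly $|W|$ real tori of dimension $g$.
\end{theorem}

We now outline the argument and its relation to earlier work. Craw and Ishii~\cite[\S8]{CI}, and then Yamagishi, cross walls one at a time and cover a region in $K$-theory by $\Lambda$-translates of chambers. This shows that $L$ is surjective, and so gives the first assertion of Theorem~\ref{thm:main}(ii) with $Y_\theta$ replaced by its normalisation. What we add is the normality of $Y_\theta$ and the determination of the fibres of $L$. When $g=0$ there are no tori, and the chamber structure is known from Wemyss~\cite{We} and Bellamy--Craw--Schedler~\cite{BCS}. When $G$ is Abelian, Theorem~\ref{thm:fibres} may be viewed as a tropical counterpart of the spectral theorem for dimers of Kenyon and Okounkov~\cite{KO}; see Bocklandt~\cite{Bo} for the link between tropical curves and \cite{CI}. Our proof uses no toric geometry.

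The first step is to construct the tautological bundle directly. Away from the fibre over the origin it is determined by a Weyl chamber. A pair $(\lambda,\beta)\in\Mov\times B$ defines a degree on sheaves supported on that fibre, and we show in \S\ref{sec:optimal} that the duals of tautological bundles are the extensions of largest degree. This extends the inequalities of \cite[Theorem~5.9]{CI} to arbitrary $G$. The idea of optimising an extension across a divisor comes from Langton~\cite{La} and Chen--Sun~\cite{ChS}.

The second step, in \S\ref{sec:param}, is to decide when two pairs $(\lambda,\beta)$ give the same $\theta$. We complete the proofs in \S\ref{sec:proofs}. Normality is obtained by writing the local functions on $Z_\lambda$ as traces. This needs versions of theorems of Mehta--Ramanathan and Faltings for sheaves with nonreduced support, which we postpone to \S\ref{sec:technical}.

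\medskip
\noindent\textbf{Conventions} A \emph{resolution} is a projective crepant resolution of $X$, and isomorphisms between partial resolutions are over $X$. We write $q_\lambda(\beta)$ for $q_\lambda(\beta,\beta)$, and we identify a line bundle with its first Chern class in intersection products.

\section{Moduli of $G$-constellations}

This section fixes notation and lists the known results that we use.

\subsection{Chambers and Fourier--Mukai transforms}

Put $V=\C^3$ and regard equivariant sheaves on $V$ as modules over $A=\C[V]\rtimes G$. This algebra has global dimension three and is Cohen--Macaulay over $\C[X]$. Let $\mc N$ be the affine scheme of $A$-module structures on the representation $R$. Then $\Mbar_\theta$ is the good quotient of the $\theta$-semistable locus of $\mc N$ by $\operatorname{Aut}_G(R)$, see \cite{Ki}. Given a vector bundle $T$ with a right $A$-action on a resolution $Y$, we write
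\[
\Phi=\RR\Hom(T,-),\qquad\Psi=T\otimes_A^{\mathbf L}-,\qquad F_y=\Phi(\owe_y)=T^\vee|_y.
\]

The following facts are in \cite{BKR} and \cite[\S\S2, 3.1, 3.2]{CI}. A parameter is \emph{generic} if semistability implies stability. The generic parameters form a dense union of finitely many open rational polyhedral cones, the \emph{chambers}. A chamber $C$ defines a fine moduli space $\mc M_C$, which is a resolution, with tautological bundle $\mc R=\bigoplus_\rho\mc R_\rho\otimes\rho$. It is normalised so that $\mc R_{\rho_0}=\owe$ for the trivial representation $\rho_0$. For $T_C:=\mc R^\vee$, the functors $\Phi_C$ and $\Psi_C$ are inverse equivalences between $D^b(\mc M_C)$ and $D^b(A)$, and $C$ is the set of parameters for which every $F_y$ is stable. The class
\[
L_C(\theta)=\sum_\rho\theta(\rho)\,c_1(\mc R_\rho)
\]
is ample for $\theta\in C$. For rational $\theta\in\overline C$ it is the pullback of $\owe(1)$ under a projective morphism $\mc M_C\to\Mbar_\theta$ that maps birationally onto $Y_\theta$.

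\subsection{Crepant partial resolutions}\label{sec:mmp}

We use the following standard consequences of the minimal model programme, see \cite{KM,BCHM} and \cite[\S3.2]{Ya}. The resolutions $\tau\colon Y\to X$ are finite in number and isomorphic in codimension one. Their exceptional divisors form a basis of $N^1:=\Pic(Y)_\R$, and a class is determined by its degrees on curves in $\tau^{-1}(0)$. The cones $\Nef(Y)$ are rational polyhedral, are spanned by semiample classes, and have convex union $\Mov$.

A class $\lambda\in\Nef(Y)$ is pulled back from an ample class on a crepant partial resolution $Z_\lambda$ that does not depend on $Y$, and every polarised crepant partial resolution arises thus. Two resolutions of $Z_\lambda$ agree over the complement of a finite subset of $Z_\lambda$. The class $\lambda$ lies on the boundary of $\Mov$ exactly when some divisor $E$ is contracted on $Z_\lambda$. In that case, the $E$-minimal model programme over $Z_\lambda$ shows that $\lambda$ lies in a facet of some $\Nef(Y')$ whose contraction has exceptional locus $E$.

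It follows that $Z_{L_C(\theta)}$ is the normalisation of $Y_\theta$ for rational $\theta\in\overline C$. Hence the maps $L_C|_{\overline C}$ glue to a continuous map $L\colon\Theta\to\Mov$.

\begin{lemma}\label{lem:q}
For $\lambda\in\Nef(Y)$, the form $q_\lambda$ on $B$ is positive semidefinite. Its radical $B_\lambda$ is spanned by the $E_i$ that are contracted to points of $Z_\lambda$.
\end{lemma}
\begin{proof}
The class $\lambda$ is a positive combination of pullbacks $H$ of general very ample divisors on $Z_\lambda$. The smooth surface $H$ misses the divisors that are contracted to points. It meets the other $E_i$ in nonzero curves without common components. These curves are contracted by $\tau$, so their intersection matrix on $H$ is negative definite.
\end{proof}

\subsection{The moduli away from the origin}\label{sec:weyl}

The open set $Y^\circ=Y\setminus\tau^{-1}(0)$ is the same for all resolutions. Choose one line from each $G$-orbit of lines in $V$ with nontrivial pointwise stabiliser, and let $G_1,\dots,G_t\subset\SL(2,\C)$ be these stabilisers. The McKay correspondence identifies the parameter space $\Theta(G_j)$ with the real Picard group of the minimal resolution of $\C^2/G_j$. It carries an ADE root system whose dominant chamber is the ample cone, and the setwise stabiliser of the line acts on it by diagram automorphisms.

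Let $\mathfrak h\subseteq\bigoplus_j\Theta(G_j)$ be the subspace fixed by these automorphisms, and let $W$ be their centraliser in the product of the Weyl groups. Then $W$ is a reflection group on $\mathfrak h$. Its chambers, which we call \emph{Weyl chambers}, are the nonempty intersections of $\mathfrak h$ with the chambers of the full root system. Restriction to the slices sends $\lambda\in\Mov$ to a dominant element $\bar\lambda\in\mathfrak h$. Define
\[
\kappa\colon\Theta\to\mathfrak h,\qquad\kappa(\theta)=(\theta\circ\operatorname{Ind}_{G_j}^G)_j.
\]
In terms of class functions this is restriction to the $G_j$. It is surjective because a nonidentity element of $G$ fixes at most one line pointwise.

Over the smooth locus of $X$, each $T_C$ is identified with the dual of the direct image of $\owe_V$. We say that two such bundles \emph{agree} on an open set if the resulting isomorphism extends to it.

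\begin{lemma}\label{lem:weyl}
\begin{enumerate}
\item[(i)] The map $\kappa$ sends each chamber $C$ into a Weyl chamber $w(C)$, and every Weyl chamber occurs. For $\theta\in\overline C$ and $\lambda=L(\theta)$, the point $\kappa(\theta)$ is the unique element of $W\bar\lambda$ in the closure of $w(C)$.
\item[(ii)] The bundles $T_C$ and $T_{C'}$ agree on $Y^\circ$ if and only if $w(C)=w(C')$. We write $M_w=T_C|_{Y^\circ}$ for $w=w(C)$.
\item[(iii)] If $\lambda\in\Mov$ and $\overline w\cap\overline{w'}$ meets $W\bar\lambda$, then $M_w$ and $M_{w'}$ agree off the divisors that are contracted on $Z_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Near a nonzero point of the $j$th line, induction identifies $\theta$-stable $G$-constellations with $\kappa(\theta)$-stable $G_j$-constellations, and the moduli space is locally the product of a line with the moduli space for $\C^2/G_j$ (see the proof of \cite[Proposition~4.4]{CI}). The assertions therefore follow from the two-dimensional theory~\cite{Kr,CS}. There the GIT chambers are the chambers of the root system, and $L(\eta)$ is the dominant conjugate of $\eta$. Moreover, for $\eta$ in the closure of a chamber, the constellations parametrised by that chamber are $\eta$-stable off the curves on which $L(\eta)$ has degree zero. Hence they remain stable for every chamber whose closure contains $\eta$.
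\end{proof}

\section{The chamber structure via optimal extensions}\label{sec:optimal}

In this section we translate stability into a maximality property of $T_C$, and use it to construct chambers. Fix a resolution $Y$ and let $j\colon Y^\circ\to Y$ be the inclusion.

\subsection{Degrees of central sheaves}

Call a coherent sheaf \emph{central} if it is supported on $\tau^{-1}(0)$, and let $K_0(Y)$ be the Grothendieck group of central sheaves. For a central sheaf $F$, the class $\ch_1(F)\in\Lambda$ is its divisorial cycle. For $(\lambda,\beta)\in N^1\times B$, define the \emph{degree}
\[
d(F)=d_{\lambda,\beta}(F):=\lambda\cdot\ch_2(F)+\lambda\cdot\beta\cdot\ch_1(F).
\]
It vanishes on points, and it equals $\lambda\cdot[F]$ when $F$ is one-dimensional with cycle $[F]$. For a line bundle $\mc L$ and an effective $D\in\Lambda$ we have
\begin{equation}\label{eq:line}
\begin{aligned}
d(\mc L|_D)&=\lambda\cdot D\cdot(\mc L+\beta)+\tfrac12q_\lambda(D),\\
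d(\mc L(D)|_D)&=\lambda\cdot D\cdot(\mc L+\beta)-\tfrac12q_\lambda(D).
\end{aligned}
\end{equation}
Suppose $H$ is an effective divisor of class $k\lambda$ that contains no $E_i$. Since $K_Y=0$, Riemann--Roch gives
\begin{equation}\label{eq:dH}
k\,d(F)=d_H(F\otimes^{\mathbf L}\owe_H),\quad\text{where}\quad d_H(Q):=\chi(Q)+(\beta+\tfrac12H)\cdot[Q].
\end{equation}

Now let $Y=\mc M_C$. Riemann--Roch also gives
\[
\theta(\Phi_CF)=L_C(\theta)\cdot\ch_2(F)+\gamma\cdot\ch_1(F),\qquad\gamma=\sum_\rho\theta(\rho)\ch_2(\mc R_\rho)\in B^*.
\]
The equivalence $\Phi_C$ identifies $K_0(Y)$ with $R(G)$ and the class of a point with $R$. Hence $\theta\mapsto(L_C(\theta),\gamma)$ is an isomorphism $\Theta\cong N^1\oplus B^*$. In particular, there is a unique parameter $\theta_C(\lambda,\beta)$ whose composite with $\Phi_C$ is $d_{\lambda,\beta}$. Define the closed set
\[
\Omega_C=\{(\lambda,\beta)\mid\theta_C(\lambda,\beta)\in\overline C\}\subseteq\Nef(\mc M_C)\times B.
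\]
If $\theta\in\overline C$ and $q_\lambda$ is nondegenerate for $\lambda=L(\theta)$, then $\theta=\theta_C(\lambda,\beta)$ for a unique $\beta=:\beta_C(\theta)$, and $\theta_C$ is a local homeomorphism at $(\lambda,\beta)$.

For $D\in\Lambda$, let $\Omega_C+D$ be the translate in the second factor. The parameter \emph{associated} to $(\lambda,\beta)\in\Omega_C+D$ is $\theta_C(\lambda,\beta-D)$. It equals $d_{\lambda,\beta}\circ\Psi$, where $\Psi$ is formed from $T_C(-D)$.

\subsection{Optimal extensions}

An \emph{extension} of a vector bundle $M$ on $Y^\circ$ is a coherent subsheaf $T\subset j_*M$ that restricts to $M$. For two extensions and an additive function $d$ on $K_0(Y)$, put
\[
d(T':T)=d\big(T'/(T\cap T')\big)-d\big(T/(T\cap T')\big).
\]
Then $d(T'':T)=d(T'':T')+d(T':T)$.

\begin{definition}
An extension $T$ is \emph{optimal} if $d(T':T)\le0$ for every extension $T'$. Equivalently:
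\begin{enumerate}
\item[(O1)] every central quotient of $T$ has degree $\ge0$; and
\item[(O2)] every coherent subsheaf of $j_*M/T$ has degree $\le0$.
\end{enumerate}
\end{definition}

Both conditions pass to direct summands and to finite direct sums. If $T$ is reflexive, then every nonzero coherent subsheaf of $j_*M/T$ is pure of dimension two.

\begin{lemma}\label{lem:exist}
If $\lambda$ is ample, then $M$ has a reflexive extension that is optimal for $d_{\lambda,\beta}$.
\end{lemma}
\begin{proof}
Take a reflexive extension $P$, and embed it with torsion-free quotient in $\mc L^{\oplus n}$ for a line bundle $\mc L$. By Lemma~\ref{lem:q} we may twist $P$ and $\mc L$ by an element of $\Lambda$ so that $\lambda\cdot E_i\cdot(\mc L+\beta)<0$ for all $i$. A coherent subsheaf of $j_*M/P$ is filtered by subsheaves of $j_*j^*\mc L/\mc L$. Each of these lies in some $\mc L(D)|_D$ with quotient of dimension at most one. Thus $P$ satisfies (O2) by \eqref{eq:line}, and $d(P'\cap P:P')\ge0$ for every extension $P'$.

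It therefore suffices to minimise $d$ over the central quotients of $P$. Write $P$ as a quotient of $\mc L_1^{\oplus m}$ for a line bundle $\mc L_1$. A central quotient is filtered by $m$ quotients of $\mc L_1$, each of degree $d(\mc L_1|_D)+\lambda\cdot\ell$ for an effective divisor $D$ and an effective $1$-cycle $\ell$. As $q_\lambda$ is positive definite and $\lambda$ is ample, only finitely many such numbers lie below any given bound. So the minimum is attained and an optimal extension exists. Its double dual is also optimal.
\end{proof}

\subsection{Stability and optimality}

\begin{lemma}\label{lem:sub}
Let $T$ be a locally free extension of $M_w$ that is preserved by $A$ and satisfies $\Psi(F_y)\cong\owe_y$ for all $y$. Suppose that $T$ is optimal for an additive function $d$ vanishing on points. Let $y\in\tau^{-1}(0)$ and let $S\subseteq F_y$ be a submodule. Then:
\begin{enumerate}
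\item[(i)] $\Psi S$ has cohomology only in degrees $-1$ and $0$;
\item[(ii)] every quotient of $\mc H^0(\Psi S)$ has degree $\ge0$;
\item[(iii)] every nonzero subsheaf of $\mc H^{-1}(\Psi S)$ has dimension two and degree $\le0$.
\end{enumerate}
Consequently $F_y$ is semistable for $\theta=d\circ\Psi$, for every $y\in Y$.
\end{lemma}
\begin{proof}
If $N$ is a module supported at the origin, then $\Psi N$ is a complex
\begin{equation}\label{eq:complex}
P^{-3}\to P^{-2}\to P^{-1}\to P^0
\end{equation}
of summands of powers of $T$, exact on $Y^\circ$. Thus $\mc H^{-3}(\Psi N)=0$, the sheaf $\mc H^0(\Psi N)$ is a quotient of $P^0$, and $\mc H^{-2}(\Psi N)$ embeds in $j_*j^*P^{-3}/P^{-3}$. The triangle $\Psi S\to\owe_y\to\Psi(F_y/S)$ gives $\mc H^{-2}(\Psi S)=0$ and $\mc H^{-1}(\Psi S)\cong\mc H^{-2}(\Psi(F_y/S))$. This proves (i)--(iii), whence $\theta(S)\ge0$.

The unstable locus is closed, and its part in $Y^\circ$ is invariant under the scaling action of $\C^*$. Since it misses $\tau^{-1}(0)$ and $\tau$ is proper, it is empty.
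\end{proof}

For the converse we compare two tilted hearts, as Bayer and Macr\`i~\cite{BM} do for the local projective plane. The bounds on cohomological degrees below are obtained as in \cite[\S3]{CLY}.

\begin{theorem}\label{thm:criterion}
A parameter $\theta$ lies in $\overline C$ if and only if $T_C$ is optimal for $d=\theta\circ\Phi_C$.
\end{theorem}
\begin{proof}
Sufficiency follows from Lemma~\ref{lem:sub}. Optimality is a closed condition, so for necessity we may take $\theta\in C$. Among modules supported at the origin, let $\mc A_-$ consist of those whose nonzero quotients have $\theta<0$, and $\mc A_+$ of those whose submodules have $\theta\ge0$. This is a torsion pair. Its tilt $\mc B=\langle\mc A_+,\mc A_-[-1]\rangle$ is the heart of a bounded t-structure, and $\theta\ge0$ on $\mc B$.

We claim that objects of $\Psi\mc B$ have cohomology only in degrees $-1$ and $0$. For $N\in\mc A_-$ we have $\Hom(\Psi N,\owe_y)=\Hom(N,F_y)=0$ for all $y$, so $\mc H^0(\Psi N)=0$ as required. Now let $N\in\mc A_+$. Nonzero maps $F_{y_i}\to N$ for distinct points $y_i$ give an injection $\bigoplus F_{y_i}\to N$, because the kernel has $\theta\le0$ and so is a sum of some of the $F_{y_i}$. Hence
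\[
\Hom(\Psi N,\owe_y[3])\cong\Hom(F_y,N)^*=0
\]
for all but finitely many $y$. At such points $P^{-3}$ is a subbundle of $P^{-2}$ in \eqref{eq:complex}, so the torsion sheaf $\mc H^{-2}(\Psi N)$ has finite support. As it is pure of dimension two or zero, it vanishes. This proves the claim.

By \cite[Lemma~1.1.2]{Po}, the central sheaves lying in $\Psi\mc B$ and those lying in $\Psi\mc B[-1]$ form a torsion pair $(\mc T,\mc F)$. Clearly $d\ge0$ on $\mc T$ and $d\le0$ on $\mc F$. If $F\in\mc F$, then $\Phi F$ lies in degrees $1$ and $2$, so $\Hom(T_C,F)=0$. Thus central quotients of $T_C$ lie in $\mc T$, giving (O1). If $F\in\mc T$, then $\Ext^1(F,T_C)=H^2(\Phi F)^*=0$. Since $j_*j^*T_C$ is torsion-free, no nonzero $F\in\mc T$ embeds in $j_*j^*T_C/T_C$. The coherent subsheaves of this quotient therefore lie in $\mc F$, giving (O2).
\end{proof}

\begin{lemma}\label{lem:bounded}
The points $\beta_C(\theta)$ form a bounded subset of $B$. Hence $\theta_C(\Omega_C)=\overline C$.
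\end{lemma}
\begin{proof}
Put $\beta=\beta_C(\theta)$ and $q=q_{L(\theta)}$. The summand $\owe$ of $T_C$ is optimal, and comparison with $\owe(-D)$ gives $q(\beta)\le q(\beta-D)$ for all $D\in\Lambda$.

Fix a nonzero function on $X$ that vanishes at $0$. Let $a_i>0$ be its order along $E_i$, and put $e_i=a_iE_i$. Since $L(\theta)$ is nef, the numbers $c_{il}=-q(e_i,e_l)$ for $i\ne l$ and $c_i=\sum_lq(e_i,e_l)$ are nonnegative. Write $\beta=\sum y_ie_i$ and suppose that some $y_i>g$. Then there are $t\ge0$ and a nonempty set $J$ with $y_i>t+1$ for $i\in J$ and $y_l\le t$ for $l\notin J$. For $D=\sum_{i\in J}e_i$ we get
\[
q(D,\beta)=\sum_{i\in J,\,l\notin J}c_{il}(y_i-y_l)+\sum_{i\in J}c_iy_i\ \ge\ q(D)>0.
\]
So $q(\beta-D)<q(\beta)$, a contradiction. By symmetry $|y_i|\le g$ for all $i$. The second statement follows by taking limits of points of $C$.
\end{proof}

\subsection{Constructing chambers}

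\begin{proposition}\label{prop:cover}
Let $Y$ be a resolution and $w$ a Weyl chamber. The sets $\Omega_C+D$ with $\mc M_C\cong Y$, $w(C)=w$ and $D\in\Lambda$ cover $\Nef(Y)\times B$. Finitely many of them cover the part over any bounded subset of $B$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:bounded} it suffices to cover a dense subset of $\Amp(Y)\times B$. We may therefore assume that $d=d_{\lambda,\beta}$ vanishes on a class in $K_0(Y)$ only if every $d_{\lambda',\beta'}$ does. In particular, two-dimensional central sheaves have nonzero degree. Let $T$ be a reflexive optimal extension of $M=M_w$, and put $\mc E=\mc End(T)$.

\step{Step 1} Let $U\subseteq Y$ have finite complement. We claim that every homomorphism $T|_U\to(j_*M/T)|_U$ is zero. Its image extends both to a central quotient of $T$ and to a coherent subsheaf of $j_*M/T$. These have the same degree, which is zero by (O1) and (O2). The subsheaf is then not two-dimensional, so it is zero.

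Taking $U=Y$ shows that every endomorphism of $M$ preserves $T$. In particular $A$ acts on $T$. Taking $U$ to be the locus where $T$ is locally free shows that $\Hom(\mc E,\owe_D(D))=0$ for every effective $D\in\Lambda$. Serre duality gives $H^2(\mc E|_D)=0$. The fibres of $\tau$ have dimension at most one away from the $E_i$, so $H^2(Y,\mc E)=0$ by the theorem on formal functions.

\step{Step 2} We show that $T$ is locally free with $\RR\Hom(T,T)=A$. Since $M$ is the restriction of some $T_C$, the complex $\RR\tau_*\mc E$ equals $A$ on $X\setminus\{0\}$. As $A$ has depth three, $H^0(Y^\circ,\mc E)=A$ and $H^1(Y^\circ,\mc E)=0$. Step~1 now gives $H^0(Y,\mc E)=A$ and $H^2_{\tau^{-1}(0)}(Y,\mc E)=0$. By Grothendieck duality and local duality, the $\C[X]$-module $\Ext^1(\mc E,\owe_Y)$ vanishes at $0$. Since $\mc E^\vee\cong\mc E$, there is an exact sequence
\[
0\to H^1(\mc E)\to\Ext^1(\mc E,\owe_Y)\to H^0(\mc Ext^1(\mc E,\owe_Y))\to H^2(\mc E)=0
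\]
whose terms are supported at $0$. Hence $H^1(\mc E)=0$, and the reflexive sheaf $\mc E$ is locally free. A reflexive module over a regular local ring is free if its endomorphism ring is free~\cite[Theorem~4.4]{AG}, so $T$ is locally free.

\step{Step 3} It follows that $\Phi\Psi\cong\mathrm{id}$. The cone $Q$ of the counit $\Psi F_y\to\owe_y$ has proper support and $\Phi Q=0$. Serre duality gives
\[
\Hom(Q,\Psi F_y[1])=\Hom(F_y,\Phi Q[2])^*=0.
\]
So the triangle splits, and $\Psi F_y\cong\owe_y$ because $\owe_y$ is indecomposable. By Lemma~\ref{lem:sub}, $T^\vee$ is a family of semistable $G$-constellations for $\theta=d\circ\Psi$.

\step{Step 4} Suppose $\theta(\sigma)=0$ for some $\sigma\in R(G)$. By the choice of $(\lambda,\beta)$, we have $\ch_1(\Psi\sigma)=0$, and $\ch_2(\Psi\sigma)$ is numerically trivial. Riemann--Roch then shows that $\sigma=\Phi\Psi\sigma$ is an integer multiple of $R$. Thus $\theta$ is generic, say $\theta\in C$. The classifying morphism $Y\to\mc M_C$ is proper, birational and crepant between smooth varieties, so it is an isomorphism. Under it $T$ is a twist of $T_C$ by a line bundle. Comparing invariant parts gives $T=T_C(-D)$ with $D\in\Lambda$. Hence $w(C)=w$ and $(\lambda,\beta)\in\Omega_C+D$.
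\end{proof}

\section{Parametrising $\Theta$}\label{sec:param}

This section glues the maps $\theta_C$ into a single map $\Pi$, and determines how $\beta_C$ changes across a wall.

\subsection{The map $\Pi$}\label{sec:Pi}

Let $P$ be an extension of $M_w$ that is preserved by $A$, and put $P_\sigma=P\otimes_{\C[G]}\sigma$ for a representation $\sigma$. Tensoring $P$ with the Koszul resolution of the simple module $\rho$ at the origin gives a complex $K_\rho(P)$ with central cohomology. Its term in degree $-i$ is $P_{\sigma_i}$, where $\sigma_i=\rho\otimes\bigwedge^iV^*$. If $P'$ is a second such extension, comparison with $K_\rho(P\cap P')$ gives
\begin{equation}\label{eq:koszul}
d(K_\rho(P'))-d(K_\rho(P))=\sum_{i=0}^3(-1)^i\,d(P'_{\sigma_i}:P_{\sigma_i}).
\end{equation}
If $(\lambda,\beta)\in\Omega_C+D$, then $T=T_C(-D)$ is optimal for $d_{\lambda,\beta}$ by Theorem~\ref{thm:criterion}, and the associated parameter is given by $\theta(\rho)=d_{\lambda,\beta}(K_\rho(T))$.

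\begin{proposition}\label{prop:glue}
Suppose $(\lambda,\beta)$ lies in both $\Omega_C+D$ and $\Omega_{C'}+D'$, with associated parameters $\theta$ and $\theta'$. If $\kappa(\theta)=\kappa(\theta')$, then $\theta=\theta'$.
\end{proposition}
\begin{proof}
Both $\mc M_C$ and $\mc M_{C'}$ map to $Z_\lambda$. Remove from $Z_\lambda$ a finite set off which they agree, together with the images of the noncompact contracted divisors. This removes only finitely many points lying over $0\in X$. Let $U$ be the common preimage of what remains.

The degree $d_{\lambda,\beta}$ of a central sheaf on either resolution depends only on its restriction to $U$. Indeed, by linearity in $\lambda$ it can be computed from \eqref{eq:dH} on hyperplane sections of $Z_\lambda$ that avoid those points.

By Lemma~\ref{lem:weyl}(iii), the restrictions to $U$ of $T=T_C(-D)$ and $T'=T_{C'}(-D')$ extend the same bundle on $U\cap Y^\circ$. Both satisfy (O1) and (O2) on $U$, since subsheaves and quotients extend from $U$. Hence $d(T'_\sigma:T_\sigma)=0$ for every $\sigma$, and \eqref{eq:koszul}, applied on $U$, gives $\theta=\theta'$.
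\end{proof}

\begin{definition}
Let $\lambda\in\Mov$, $\eta\in W\bar\lambda$ and $\beta\in B$. By Proposition~\ref{prop:cover} there are $C$ and $D$ with $\eta\in\overline{w(C)}$ and $(\lambda,\beta)\in\Omega_C+D$. Define $\Pi(\eta,\lambda,\beta)$ to be the associated parameter.
\end{definition}

This parameter has $L=\lambda$, and $\kappa=\eta$ by Lemma~\ref{lem:weyl}(i). By Proposition~\ref{prop:glue} it is independent of the choices. The finiteness in Proposition~\ref{prop:cover} shows that $\Pi$ is continuous. By construction $\Pi$ is invariant under translation of $\beta$ by $\Lambda+B_\lambda$, and its value is rational when $\lambda$ and $\beta$ are. It is surjective by Lemma~\ref{lem:bounded}.

\subsection{Reflections}\label{sec:reflect}

Suppose that a facet of $\Nef(Y)$ defines a contraction $Y\to Z$ of a compact prime divisor $E$ onto a curve $\Gamma$. The local ring $O=\owe_{Z,\Gamma}$ is a rational double point. The Galois group of its residue field permutes the vertices of the Dynkin diagram transitively, so the type is $A_1$ or $A_2$. In both cases the general fibre $\ell$ of $E\to\Gamma$ has $E\cdot\ell=-2$. Define
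\[
s(x)=x+(x\cdot\ell)E\qquad\text{for }x\in N^1.
\]
This involution preserves $\Lambda$. For $\lambda$ in the facet we have $\lambda\cdot E\equiv(\lambda\cdot\Gamma)\ell$, so
\begin{equation}\label{eq:isometry}
\lambda\cdot s\beta\cdot sx=\lambda\cdot\beta\cdot x\qquad\text{for }\beta\in B,\ x\in N^1.
\end{equation}
If $\lambda\cdot\Gamma>0$, then $s|_B$ is the $q_\lambda$-orthogonal reflection in $E$. If $\lambda\cdot\Gamma=0$, it is the identity modulo $B_\lambda$. By \S\ref{sec:mmp}, every generator of $W_\lambda$ arises in this way. Thus $W_\lambda$ preserves a positive definite lattice in $B/B_\lambda$, and so it is finite.

\begin{proposition}\label{prop:reflect}
For $\lambda$ in the facet, $\Pi(\eta,\lambda,s\beta)=\Pi(\eta,\lambda,\beta)$.
\end{proposition}
\begin{proof}
Choose $w$ with $\eta\in\overline w$, and a reference extension $T$ of $M_w$ to $Y$ that is preserved by $A$. For an extension $P$ of $T_\sigma|_{Y^\circ}$, the difference $[P]-[T_\sigma]$ is defined in $K_0(Y)$. Put
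\[
e_\beta(P)=\lambda\cdot\ch_2([P]-[T_\sigma])+\lambda\cdot\beta\cdot c_1(P).
\]
Then $e_\beta(P')-e_\beta(P)=d_{\lambda,\beta}(P':P)$, so $e_\beta$ attains its maximum $\varepsilon_\beta(\sigma)$ on the optimal extensions. By \eqref{eq:koszul},
\[
\Pi(\eta,\lambda,\beta)(\rho)=\lambda\cdot\ch_2(K_\rho(T))+\sum_i(-1)^i\varepsilon_\beta(\sigma_i).
\]
It suffices to prove $\varepsilon_{s\beta}\ge\varepsilon_\beta$ for all $\beta$. By \eqref{eq:isometry}, we need only find, for each reflexive extension $P$, an extension $P'$ with
\begin{equation}\label{eq:want}
c_1(P')=s\,c_1(P)\quad\text{and}\quad\lambda\cdot\ch_2([P']-[P])=0.
\end{equation}

Let $S=Y\times_Z\operatorname{Spec}O$, and let $N$ be the reflexive $O$-module of sections of $P$ on $S\setminus E$. We claim that $N\cong N^\vee$. Over the strict henselisation of $O$, the module $N$ is a sum of reflexive modules of rank one. In type $A_1$ these are self-dual. In type $A_2$ the two nontrivial ones are dual to each other and Galois conjugate, so they occur equally often. Thus $N\cong N^\vee$ after this base change. Surjectivity modulo the maximal ideal $\mathfrak m$ is an open condition on $\Hom(N,N^\vee)\otimes O/\mathfrak m$, and $O/\mathfrak m$ is infinite, so the claim follows.

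Hence there is a reflexive extension $P'$ that equals $P$ away from $E$ and has $P'|_S\cong P^\vee|_S$. Then $c_1(P')-c_1(P)\in\Z E$ and $c_1(P')\cdot\ell=-c_1(P)\cdot\ell$, which gives the first equality in \eqref{eq:want}.

For a vector bundle $\mc V$ on $S$, put
\[
\nu(\mc V)=\length\big(H^0(S\setminus E,\mc V)/H^0(S,\mc V)\big)+\length H^1(S,\mc V).
\]
If $\mc V_1\subseteq\mc V_2$ agree off $E$, then $\nu(\mc V_1)-\nu(\mc V_2)=\chi(\mc V_2/\mc V_1)$, where $\chi$ is computed with lengths over $O$. Since $\omega_S$ is trivial, duality gives $\chi(\mc V_1^\vee/\mc V_2^\vee)=-\chi(\mc V_2/\mc V_1)$. So $\nu(\mc V)-\nu(\mc V^\vee)$ depends only on $\mc V|_{S\setminus E}$. Applying this to $P|_S$ and $P'|_S\cong P^\vee|_S$ shows that $\nu(P|_S)=\nu(P'|_S)$. Finally, a sheaf $F$ supported on $E$ has $\lambda\cdot\ch_2(F)=(\lambda\cdot\Gamma)\,\chi(F|_S)$. This gives the second equality.
\end{proof}

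\subsection{Crossing a wall}

\begin{proposition}\label{prop:wall}
Let $C$ and $C'$ be chambers such that $\Delta=\overline C\cap\overline{C'}$ has codimension one. For $\theta$ in a dense subset of $\Delta$, the form $q_{L(\theta)}$ is nondegenerate and
\[
\beta_{C'}(\theta)\equiv s\,\beta_C(\theta)\pmod\Lambda.
\]
Here $s$ is the involution of \S\ref{sec:reflect} if $L(\Delta)$ lies in a facet of $\Nef(\mc M_C)$ that contracts a compact divisor to a curve, and $s$ is the identity otherwise.
\end{proposition}
\begin{proof}
Take $\theta\in\Delta$ general, so that it lies in the closure of no third chamber, and put $\lambda=L(\theta)$. By Lemma~\ref{lem:bounded} we have $\theta\circ\Phi_C=d_{\lambda,\beta}$ for some $\beta$. If $\lambda$ contracted a divisor $E$ to a point, this function would vanish on $\owe_E$ and on a curve in $E$. These are two independent conditions on $\theta$, which is impossible. So $q_\lambda$ is nondegenerate and $\beta=\beta_C(\theta)$. We therefore have:
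\begin{itemize}
\item[$(*)$] if $(\lambda,\beta'')\in\Omega_{C''}+D$ has associated parameter $\theta$, then $C''\in\{C,C'\}$ and $\beta''=\beta_{C''}(\theta)+D$.
\end{itemize}

Suppose first that $\lambda$ is in the interior of $\Mov$. Since $(\lambda,\beta)$ is a boundary point of $\Omega_C$, Proposition~\ref{prop:cover} shows that it lies in some $\Omega_{C''}+D$ with $w(C'')=w(C)$ and $(C'',D)\ne(C,0)$. The associated parameter is $\theta$ by Proposition~\ref{prop:glue}. Now $(*)$ excludes $C''=C$, so $C''=C'$ and $\beta=\beta_{C'}(\theta)+D$.

Otherwise $L(\Delta)$ lies in a facet of $\Nef(\mc M_C)$ on the boundary of $\Mov$. As $L_C$ is surjective, $\Delta$ spans the full preimage of the span of this facet. So $\lambda$ is interior to the facet, and it contracts a prime divisor $E$ onto a curve.

If $E$ is noncompact, then $\kappa(\theta)$ lies in the closure of a Weyl chamber $w'\ne w(C)$. Proposition~\ref{prop:cover} gives $(\lambda,\beta)\in\Omega_{C''}+D$ with $w(C'')=w'$, and we conclude as before.

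If $E$ is compact, then Proposition~\ref{prop:reflect} and $(*)$ show that $s\beta$ is congruent modulo $\Lambda$ to $\beta$ or to $\beta_{C'}(\theta)$. The first case requires $\beta\cdot\ell\in\Z$. This fails for general $\theta$, because $\beta$ moves in an open subset of $B$ as $\theta$ moves in $\Delta$ with $\lambda$ fixed.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The fibres of $L$}

\begin{proof}[Proof of Theorem~\ref{thm:fibres}]
By \S\ref{sec:Pi} and Proposition~\ref{prop:reflect}, $\Pi$ induces a continuous surjection from the compact space $W\bar\lambda\times(\TT_\lambda/W_\lambda)$ onto $L^{-1}(\lambda)$. It remains to prove injectivity.

Fix $\theta\in L^{-1}(\lambda)$. It determines $\eta=\kappa(\theta)$. For each chamber $C$ with $\theta\in\overline C$, the solutions $\beta$ of $\theta_C(\lambda,\beta)=\theta$ form a coset of $B_\lambda$, and so define a point $b_C\in\TT_\lambda$. Every preimage of $\theta$ is one of the $b_C$. We must show that these lie in one $W_\lambda$-orbit.

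A general segment in a small ball around $\theta$ joins any two such chambers through codimension-one intersections containing $\theta$. So we may assume that $C$ and $C'$ are as in Proposition~\ref{prop:wall}, with $\theta\in\Delta$. Choose $\theta_n\to\theta$ in $\Delta$ with $\beta_{C'}(\theta_n)=s\beta_C(\theta_n)+D_n$ and $D_n\in\Lambda$. By Lemma~\ref{lem:bounded} we may pass to a subsequence on which all three terms converge. In the limit $b_{C'}=s\,b_C$, and $s$ acts on $\TT_\lambda$ either trivially or as a generator of $W_\lambda$.
\end{proof}

\subsection{The coherent component}

Call a central sheaf \emph{semistable} if it has degree zero and all its subsheaves have degree $\le0$. The next result is proved in \S\ref{sec:technical}.

\begin{proposition}\label{prop:orth}
Let $Y\to Z$ be a morphism from a resolution to a crepant partial resolution, and let $\mc L$ be the pullback of a very ample line bundle. Let $\lambda=c_1(\mc L)$, let $\beta\in B$ be rational, and let $\mc G$ be semistable for $d_{\lambda,\beta}$. For all $k\gg0$ there are a section $u\in H^0(\mc L^k)$ and a two-term complex $\mc P$ of vector bundles on $Y$, of nonzero rank, such that
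\[
u\colon\RR\Gamma(\mc P\otimes\mc L^{-k}\otimes\mc G)\longrightarrow\RR\Gamma(\mc P\otimes\mc G)
\]
is an isomorphism.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), choose $C$ with $\theta\in\overline C$, and put $Y=\mc M_C$, $\lambda=L(\theta)$ and $Z=Z_\lambda$. We show that the finite morphism $h\colon Z\to\Mbar_\theta$ is a closed immersion. The cokernel of $\owe\to h_*\owe_Z$ has $\C^*$-invariant support that is proper over $X$. So it suffices to show that the scheme $\Sigma=h^{-1}(m)$ is a reduced point whenever $m$ is the image of some $y\in\tau^{-1}(0)$.

After scaling $\theta$, we may assume that $\lambda=c_1(\mc L)$ as in Proposition~\ref{prop:orth}. The equation $\theta\circ\Phi_C=d_{\lambda,\beta}$ is a solvable rational linear system for $\beta$, so it has a rational solution. Let $0=S_0\subset\dots\subset S_n=F_y$ be a Jordan--H\"older filtration with respect to $\theta$. Then $F=\bigoplus S_i/S_{i-1}$ represents the closed semistable orbit over $m$. We have
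\[
0=\theta(S_i)=d(\mc H^0\Psi S_i)-d(\mc H^{-1}\Psi S_i),
\]
so Theorem~\ref{thm:criterion} and Lemma~\ref{lem:sub} show that all these cohomology sheaves are semistable. Apply Proposition~\ref{prop:orth} to their direct sum, taking $k$ so large that $H^0(Z,\mc L^k)\to H^0(\Sigma,\mc L^k)$ is surjective. Its conclusion then holds with $\Psi F$ in place of $\mc G$.

Represent $\RR\Gamma(\mc P\otimes\mc L^{-k}\otimes T_C)$ and $\RR\Gamma(\mc P\otimes T_C)$ by bounded complexes of finitely generated projective right $A$-modules. Tensor them with the universal module to obtain complexes $\mc K'$ and $\mc K$ of equivariant vector bundles on $\mc N$. Each $v\in H^0(\mc L^k)$ induces a map $v\colon\mc K'\to\mc K$, whose fibre at a constellation $N$ is
\[
v\colon\RR\Gamma(\mc P\otimes\mc L^{-k}\otimes\Psi N)\longrightarrow\RR\Gamma(\mc P\otimes\Psi N).
\]

The locus where $u$ is a quasi-isomorphism is open and invariant, and it contains the orbit of $F$. It therefore contains the preimage of an affine neighbourhood of $m$. On that preimage the alternating trace of $u^{-1}v$ is an invariant regular function, so it descends to the neighbourhood. At $N=F_z$ we have $\Psi N=\owe_z$, so $u(z)\ne0$ and the trace equals
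\[
\operatorname{rank}(\mc P)\cdot v(z)/u(z).
\]
Since the rank is nonzero, every function $v/u$ on $Z$ is pulled back from $\Mbar_\theta$ near $\Sigma$, and hence is constant on $\Sigma$. These functions span $\owe_\Sigma$, so $\Sigma$ is a reduced point. Thus $Y_\theta\cong Z_{L(\theta)}$, proving (i).

For (ii), take $\theta=\Pi(\bar\lambda,\lambda,\beta)$ with $\beta$ rational. Suppose now that $Z$ is smooth, and first choose a real $\beta$ for which every two-dimensional central sheaf has nonzero degree. Let $(\lambda,\beta)\in\Omega_C+D$ with $\mc M_C\cong Z$ and associated parameter $\theta$. If $y\in\tau^{-1}(0)$ and $S\subseteq F_y$ has $\theta(S)=0$, then Lemma~\ref{lem:sub} shows that $\Psi S$ is a sheaf of finite length. So the class of $S$ is a multiple of $R$, and $S$ is $0$ or $F_y$. Thus $F_y$ is stable for $y\in\tau^{-1}(0)$, and by scaling for all $y$. Hence $\theta\in C$, and this remains true for a nearby rational $\beta$.
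\end{proof}

\subsection{Consequences and examples}

Following \cite{CI}, a wall of $C$ is of \emph{type $0$} if $L_C$ is ample at its general point.

\begin{corollary}
\begin{enumerate}
\item[(i)] The chambers that define a given resolution fall into exactly $|W|$ classes under crossing walls of type $0$.
\item[(ii)] Normalise Lebesgue measure on $\Theta$ and $N^1$ by the integral parameters and by $\Pic(Y)$. The pushforward under $L$ of the measure on $\Theta$ has density
\[
|W|\cdot\det(-\lambda\cdot E_i\cdot E_l)_{1\le i,l\le g}\qquad\text{at }\lambda\in\Mov.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
The open set $L^{-1}(\Amp(Y))$ is the disjoint union of its intersections with the sets $\kappa^{-1}(w)$. Each is the image under $\Pi$ of the connected set $\Amp(Y)\times B$. This gives (i).

The bundles $\mc R_\rho$ generate $K(\mc M_C)$, so $L_C$ maps the integral parameters onto the lattice defined by $\Pic(\mc M_C)$. The kernel is $\Hom(\Lambda,\Z)$. For fixed $\lambda$, the linear part of $\theta_C(\lambda,-)$ is $-q_\lambda\colon B\to B^*$. Each of the $|W|$ tori over an ample class therefore has volume $\det q_\lambda$, which gives (ii).
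\end{proof}

\begin{example}
For the singularity $\frac13(1,1,1)$, the resolution is the total space of $\owe_{\PP^2}(-3)$. Take $\lambda=\owe(1)$ and $\beta=b\lambda$, so that $\TT_\lambda=\R/3\Z$. For $\frac12<b<\frac32$ the tautological bundles are $\owe$, $\owe(1)$ and $\owe(2)$, and
\[
\theta=(b-\tfrac32,\ 2-2b,\ b-\tfrac12).
\]
The fibre $L^{-1}(\lambda)$ is the boundary of a triangle, with one side in each of the three chambers.
\end{example}

\begin{example}
Let $G$ be Klein's simple group of order $168$. It has one class of age two, so $g=1$. There are two singular lines, of types $A_3$ and $A_2$, and in each case the setwise stabiliser induces the nontrivial diagram automorphism. Thus $W=W(B_2)\times\Z/2$. For each polarised resolution, the corresponding parameters form sixteen disjoint circles in $\Theta\cong\R^5$.
\end{example}

\section{Semistable sheaves on the central fibre}\label{sec:technical}

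In this section we prove Proposition~\ref{prop:orth}, keeping its notation. We restrict $\mc G$ to a curve and then construct $\mc P$. The support of $\mc G$ may be reducible and nonreduced, and $\mc L$ need not be ample on it, so we give the proofs in full.

\subsection{A restriction theorem}

Let $\mc Y$ be a thickening of $\tau^{-1}(0)$ on which $\mc G$ lives. Three general sections of $\mc L$ define a morphism $\pi\colon\mc Y\to\PP^2$. A general plane curve $c$ of degree $k$ gives a section $u\in H^0(Y,\mc L^k)$ that is a nonzerodivisor on $\mc G$. Let $H$ be its divisor. By \eqref{eq:dH} we have $d_H(\mc G|_H)=0$. Step~1 below follows the method of Mehta and Ramanathan~\cite{MR}.

We use the following descent principle twice. Consider a coherent sheaf on a projective curve over a field of characteristic zero, and a function $\chi+\delta\cdot[\,-\,]$, where $\delta$ is a fractional line bundle. Among the subsheaves on which this function is maximal there is a unique largest one. By uniqueness, its formation commutes with field extension, just as for the Harder--Narasimhan filtration~\cite[Theorem~1.3.7]{HL}.

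\begin{lemma}\label{lem:restrict}
For $k\gg0$ and $c$ very general, every subsheaf $Q\subseteq\mc G|_H$ has $d_H(Q)\le0$.
\end{lemma}
\begin{proof}
Let $\Bbbk\subset\C$ be a countable algebraically closed field over which $Y$, the $E_i$, $\pi$ and $\mc G$ are defined. Choose $c$ so that the ratios of its coefficients to a fixed one are algebraically independent over $\Bbbk$, and let $K\subset\C$ be the extension they generate. Then $c_K$ is the generic fibre of the universal plane curve, whose total space is a projective bundle over $\PP^2$. Hence $c_K\to\PP^2_\Bbbk$ is flat, and $\Pic(c_K)$ is generated by $\owe(1)$. In particular, each closed point of $c_K$ has degree divisible by $k$.

Suppose that $d_H(Q)>0$. By descent we may assume that $Q$ is defined over $K$. All bounds below are independent of $k$.

\step{Step 1} We extend the generic stalk of $Q$. Let $\mc F=(\pi_*\mc G)^{\vee\vee}$, a vector bundle on $\PP^2$. The sheaf $\pi_*(\mc G|_H)=(\pi_*\mc G)|_c$ has torsion of length $O(k)$, with quotient $\mc F|_c$. Let $\mc S\subseteq\mc F|_c$ be the saturation of the image of $\pi_*Q$. Write $e$ for its rank and $\det\mc S=\owe_c(a)$. The cycle $[Q]$ is a combination of the $H\cap E_i$ with bounded coefficients, so $\beta\cdot[Q]=O(k)$. Also $H\cdot[Q]=ek^2$, and $R^1\pi_*Q$ has finite length. Thus
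\[
ak+\tfrac12ek(3-k)=\chi(\mc S)\ \ge\ \chi(Q)-O(k)\ \ge\ -\tfrac12ek^2-O(k),
\]
and $a$ is bounded below.

If $e=0$, put $K'=\Bbbk$ and $N=0$. Otherwise, for $k\gg0$ we have $H^1(\bigwedge^e\mc F\otimes\owe(-a-k))=0$. So the Pl\"ucker vector of $\mc S$ lifts to a section $p$ of $\bigwedge^e\mc F\otimes\owe(-a)$ on $\PP^2_K$. Its coordinates generate a field $K'\subseteq K$ of bounded transcendence degree over $\Bbbk$.

The generic stalk of $\pi_*\owe_{\mc Y}$ acts on that of $\mc F$. After clearing denominators, this action is spanned by finitely many fixed maps $\varphi\colon\mc F\to\mc F(b)$, one of them a nonzero scalar. For each $\varphi$, the composite
\[
\textstyle\bigwedge^{e-1}\mc F^\vee\otimes\owe(a)\xrightarrow{\ \iota_p\ }\mc F\xrightarrow{\ \varphi\ }\mc F(b)\xrightarrow{\ p\wedge\ }\bigwedge^{e+1}\mc F\otimes\owe(b-a)
\]
vanishes on $c$, where $\iota_p$ is contraction with $p$. For $k\gg0$ it therefore vanishes on $\PP^2$. Since $\iota_p$ has rank at least $e$ and the kernel of $p\wedge$ has rank at most $e$, the generic image $N$ of $\iota_p$ is a submodule of rank $e$.

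In either case, let $\mc G'\subseteq\mc G$ be the largest subsheaf whose stalk over the generic point of $\PP^2$ is $N$. It is defined over $K'$.

\step{Step 2} For $k\gg0$, the curve $c$ contains no point that is algebraic over $K'$. Otherwise the conjugates of that point over $K$ would give at least $k$ such points. These impose $k$ independent linear conditions on the coefficients of $c$, which forces $\operatorname{trdeg}(K'/\Bbbk)\ge k$.

So $c_K\to\PP^2_{K'}$ is dominant and misses all closed points, and hence it is flat. It follows that $\mc G'|_H$ is the largest subsheaf of $\mc G|_H$ that agrees with $Q$ over the generic point of $c$. Thus $Q\subseteq\mc G'|_H$, and the quotient is a finite sum $\bigoplus Q_x$ of sheaves supported over closed points $x\in c_K$.

\step{Step 3} We have $d_H(Q_x)\ge0$ unless $\pi^{-1}(x)$ is a curve. In that case $x$ lies on one of finitely many irreducible curves $\Gamma\subset\PP^2$ defined over $\Bbbk$, and $c_K\cap\Gamma$ is the single reduced point $x$, of degree $k\deg\Gamma$. By Step~2, the discrete valuation ring $\owe_{c_K,x}$ dominates the local ring of $\PP^2_{K'}$ along $\Gamma$, and they have a common uniformiser $t$.

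Choose $n$ with $t^nQ_x=0$, and choose compatible coefficient fields modulo $t^n$. Then the reduction of $\mc G'|_H$ modulo $t^n$ over $x$ is obtained from that of $\mc G'$ over the generic point of $\Gamma$ by the field extension $K'(\Gamma)\subseteq K(x)$. Consider the function $\chi+\beta\cdot[\,-\,]$, computed over these fields. On sheaves supported over $\Gamma$, the degree $d$ is $\deg\Gamma$ times this function. On sheaves supported over $x$, the degree $d_H$ is $k\deg\Gamma$ times it. By descent, there is a quotient $Q_\Gamma$ of $\mc G'$, supported over $\Gamma$, with $k\,d(Q_\Gamma)\le d_H(Q_x)$.

The map $\mc G'\to\bigoplus_\Gamma Q_\Gamma$ is surjective away from finitely many fibres of $\pi$, so its cokernel has degree zero. Its kernel $\mc G''\subseteq\mc G$ therefore satisfies
\[
k\,d(\mc G'')\ \ge\ d_H(\mc G'|_H)-\sum_xd_H(Q_x)=d_H(Q)>0.
\]
This contradicts the semistability of $\mc G$.
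\end{proof}

\subsection{Orthogonal complexes}

The next lemma is a variant of a theorem of Faltings~\cite{Fa}. The proof uses Kronecker modules in the manner of \'Alvarez-C\'onsul and King~\cite{ACK}. We need the following consequence of \cite{Ki} and \cite{DW}. Let $\mc A\subseteq\Hom(U,U_1)$ be a space of linear maps between nonzero finite-dimensional vector spaces, such that
\[
\dim(\mc AU')\cdot\dim U\ \ge\ \dim U'\cdot\dim U_1\qquad\text{for all }U'\subseteq U.
\]
Then some matrix with entries in $\mc A$ defines an isomorphism $U^{\oplus a}\to U_1^{\oplus b}$ with $a,b>0$.

\begin{lemma}\label{lem:faltings}
Let $Q$ be a central sheaf of dimension at most one, and let $\mc V$ be a nonzero vector bundle on $Y$. Suppose that $\chi(\mc V\otimes Q)=0$ and that $\chi(\mc V\otimes Q')\le0$ for all $Q'\subseteq Q$. Then $\RR\Gamma(\mc P\otimes Q)=0$ for some two-term complex $\mc P$ of vector bundles of nonzero rank.
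\end{lemma}
\begin{proof}
We may assume $Q\ne0$. Fix an ample $\owe(1)$ on $Y$, and write $\chi(\mc V(n)\otimes Q')=r(Q')n+\chi(\mc V\otimes Q')$. Let $\omega$ be the dualising sheaf of the scheme-theoretic support of $Q$, and fix $n>h^0(\mc End(\mc V)\otimes\omega)$. We claim that every $Q'\subseteq Q$ satisfies
\[
h^0(\mc V(n)\otimes Q')\le r(Q')\,n,
\]
with equality only if $\chi(\mc V\otimes Q')=0$. This is clear when $H^1(\mc V(n)\otimes Q')=0$. Otherwise there is a nonzero map $Q'\to\mc V^\vee(-n)\otimes\omega$. Its kernel $Q''$ has $r(Q'')\le r(Q')-1$, so by induction
\[
h^0(\mc V(n)\otimes Q')\le r(Q'')\,n+h^0(\mc End(\mc V)\otimes\omega)<r(Q')\,n.
\]
This proves the claim. In particular $H^1(\mc V(n)\otimes Q)=0$.

For $m\gg n$, put $U=H^0(\mc V(n)\otimes Q)$ and $U_1=H^0(\mc V(m)\otimes Q)$, so that $\dim U_1/\dim U=m/n$. Let $\mc A$ be the image of $\Hom(\mc V(n),\mc V(m))$ in $\Hom(U,U_1)$. Given $U'\subseteq U$, let $Q'$ be the image of $U'\otimes\mc V^\vee(-n)\to Q$. These maps form a bounded family on the support of $Q$. So for $m$ large, independently of $U'$, we have
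\[
\dim\mc AU'=h^0(\mc V(m)\otimes Q')=r(Q')\,m+\chi(\mc V\otimes Q'),
\]
and the last term is bounded. By the claim, either $\dim U'=r(Q')n$ and that term vanishes, or $\dim U'\le r(Q')n-1$. In both cases $\dim\mc AU'\ge\frac mn\dim U'$ for large $m$.

We obtain a complex $\mc P=[\mc V(n)^{\oplus a}\to\mc V(m)^{\oplus b}]$ with $\RR\Gamma(\mc P\otimes Q)=0$. Its rank is nonzero because $an=bm$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orth}]
Take $u$ and $H$ as in Lemma~\ref{lem:restrict}. Choose $r>0$ such that $r(\beta+\frac12H)$ is integral, and put $\mc V=\owe(r(\beta+\frac12H))\oplus\owe^{\oplus(r-1)}$. Then $\chi(\mc V\otimes-)=r\,d_H$ on central sheaves of dimension at most one. Lemma~\ref{lem:faltings} gives $\mc P$ with $\RR\Gamma(\mc P\otimes\mc G|_H)=0$, and this complex is the cone of $u$.
\end{proof}

\end{document}
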